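# Approximation Schemes for Planar Connectivity Problems with Arbitrary Costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two basic tasks in Network Design are to select a cheapest $k$-connected spanning subgraph, and to raise the edge-connectivity of a graph from $k$ to $k+1$ with a cheapest set of candidate links. For planar graphs, Neuwohner, Traub, and Zenklusen recently gave PTASs for both tasks, assuming that all costs are within a constant factor of each other. Their augmentation result also requires $k$ to be constant.

We give a PTAS for planar connectivity augmentation that needs neither assumption. For every fixed $k$, we also give PTASs for the cheapest $k$-edge-connected and $k$-vertex-connected spanning subgraph of a planar graph with arbitrary nonnegative costs. The algorithm is a local search over exponentially large neighborhoods, which we explore by dynamic programming.

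## 1 Introduction

A network that must survive failures can be built from scratch or obtained by reinforcing an existing one. In both cases the available connections may differ widely in price, and one wants to reach the required connectivity as cheaply as possible.

We study the standard formalizations of these tasks. In the weighted $k$-Edge-Connected Spanning Subgraph problem ($k$-WECSS), the input is a graph with nonnegative edge costs, and we seek a $k$-edge-connected spanning subgraph of minimum cost. The vertex-connectivity version is $k$-WVCSS. In the weighted $k$-Connectivity Augmentation problem ($k$-WCAP), the input is a $k$-edge-connected graph $G$, with $k\ge1$, and a set $L$ of *links* with nonnegative costs. We seek a cheapest $F\subseteq L$ for which $G+F$ is $(k+1)$-edge-connected. Such an instance is *planar* if $G+L$ is planar. Parallel edges are allowed, and each edge or link can be bought only once.

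These problems are APX-hard in general, but planarity helps. Provan and Burk [PB99] solved planar $1$-WCAP exactly. For unit costs, PTASs for the spanning subgraph problems were found for $k=2$ [CGSZ04] and $k=3$ [Zhe17]. Neuwohner, Traub, and Zenklusen [NTZ25] then obtained PTASs for all three problems and every fixed $k$, provided that the *cost ratio* $\Delta$ between the largest and the smallest cost is bounded.

Much less is known for arbitrary costs. Berger, Czumaj, Grigni, and Zhao [BCGZ05] gave quasi-polynomial-time approximation schemes for planar $2$-WECSS and $2$-WVCSS. Berger and Grigni [BG07] improved the first of these to a PTAS.

The cost assumption in [NTZ25] comes from the framework of Baker [Bak94] and Klein [Kle05]. There, one buys edges worth a small fraction of the total cost, so that the rest of the instance splits into pieces of bounded treewidth. This is affordable only if the instance has first been thinned to total cost $O(c(\mathrm{OPT}))$. In [NTZ25], this bound is obtained by counting edges and links, which requires comparable costs.

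We avoid thinning altogether. We decompose only the union of the current solution and an optimal one, and we do so only in the analysis.

### 1.1 Our results

Our main result removes both assumptions from the main theorem of [NTZ25]. Throughout, $m$ is the number of edges and links, and running times count arithmetic operations. All algorithms are deterministic.

**Theorem 1.1.** *Planar $k$-WCAP admits a PTAS for arbitrary nonnegative costs, with $k$ part of the input. A $(1+\varepsilon)$-approximation can be computed in time $f(\varepsilon)\cdot m^{O(1/\varepsilon)}$.*

For $k\ge2$ and arbitrary costs, the best previous guarantee we know of is the factor $1.5+\varepsilon$ for general graphs [TZ23]. Theorem 1.1 also improves the exponent in the running time bound of [NTZ25], which is $2^{O(k\Delta^2/\varepsilon^2)}$. The problem is NP-hard with unit costs for every $k\ge2$ [NTZ25], so there is no FPTAS unless $\mathrm P=\mathrm{NP}$.

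The same method handles spanning subgraphs.

**Theorem 1.2.** *For every fixed $k$, planar $k$-WECSS and planar $k$-WVCSS admit PTASs for arbitrary nonnegative costs, with running time $f(k,\varepsilon)\cdot m^{O(k/\varepsilon)}$.*

*The same holds if each vertex $v$ has a requirement $r(v)\in\{1,\dots,k\}$, and each pair $u,v$ must be joined by $\min\{r(u),r(v)\}$ edge-disjoint paths, or by that many internally vertex-disjoint paths.*

To our knowledge, no PTAS for arbitrary costs was known for planar $k$-WECSS with $k\ge3$, or for planar $k$-WVCSS with $k\ge2$. No planar graph is $6$-vertex-connected, so Theorem 1.2 covers $k$-WVCSS for all $k$.

For bounded cost ratios, the spanning subgraph schemes of [NTZ25] keep two advantages. They run in linear time for fixed $k$, and the one for $k$-WECSS extends to unbounded $k$. We leave open whether planar $k$-WECSS has a PTAS when both $k$ and the costs are unrestricted.

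### 1.2 Further related results

In general graphs, $k$-WECSS has a $2$-approximation [KV94], and $k$-WVCSS has recently been approximated within a constant independent of $k$ [BN26]. If edges may be bought several times, contraction decomposition gives a planar PTAS for every fixed edge-connectivity [DHM10]. Le [Le26] obtains PTASs for many planar problems through embeddings into graphs of logarithmic treewidth. These embeddings reroute edges along paths, which need not preserve the disjointness required here.

Several of our ingredients have precedents.

- Measuring distances in the vertex-face graph, and using a buffer of width $O(k)$ to confine small cuts, are ideas of [NTZ25].
- Analyzing local search through a planar graph built from the current and an optimal solution goes back to [MR10, CH12]. Those exchanges have constant size and apply to unweighted problems.
- Klein and Marx [KM14] use a known solution to enumerate the states of a dynamic program when its union with an unknown solution has small treewidth (see also [MPP18]). They obtain exact subexponential algorithms.
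- Traub and Zenklusen [TZ23] use dynamic programming to find large improving moves for connectivity augmentation.

### 1.3 Organization of the paper

Section 2 states three technical results and derives Theorems 1.1 and 1.2 from them. Section 3 shows that a solution far from optimal has an improving neighbor. Section 4 shows how to find such an improvement. Section 5 reduces planar augmentation for arbitrary $k$ to a problem with connectivity requirement three.

## 2 Overview of techniques

### 2.1 A common generalization

We work with a problem that includes both edge- and vertex-connectivity, and in which short paths may be sold as single items. The latter feature is needed only for Theorem 1.1.

**Definition 2.1.** An instance of *planar $k$-Bundled Network Design* ($k$-BND) consists of

- a connected loopless planar graph $G=(V,E)$ with $n\ge2$ vertices and $m$ edges,
- requirements $r\colon V\to\{1,\dots,k\}$ and capacities $q\colon V\to\{1,\dots,k\}$, and
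- a partition of $E$ into *bundles* with nonnegative costs. Each bundle is a path with at most five edges, and no vertex is an inner vertex of two bundles.

For $F\subseteq E$ and distinct $u,v\in V$, a *$u$-$v$ separator for $F$* is a set $K\subseteq F\cup(V\setminus\{u,v\})$ that meets every $u$-$v$ path in $(V,F)$. Its *capacity* is $|K\cap E|+q(K\cap V)$. The set $F$ is *feasible* if, for all $u\ne v$, every such separator has capacity at least $\min\{r(u),r(v)\}$.

A *solution* is a feasible union $F$ of bundles. The goal is to minimize the total cost $c(F)$ of its bundles.

We assume that $E$ is feasible, which can be tested by maximum flow computations, and we write $\mathrm{OPT}$ for an optimal solution.

**Theorem 2.2.** *For $\varepsilon\in(0,1]$, a $(1+\varepsilon)$-approximation for planar $k$-BND can be computed in time $f(k,\varepsilon)\cdot m^{O(k/\varepsilon)}$.*

*Proof of Theorem 1.2.* Make every edge a bundle. By Menger's theorem, $q\equiv k$ models edge-disjoint paths and $q\equiv1$ models internally vertex-disjoint paths. For $k$-WECSS and $k$-WVCSS, take $r\equiv k$. For $k$-WVCSS, first keep only a cheapest edge of each parallel class. ∎

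### 2.2 Local search via face distances

Fix a plane drawing of $G$, which all subgraphs inherit. Call $H\subseteq E$ *connecting* if $(V,H)$ is connected. Every feasible set is connecting, because $r\ge1$.

**Definition 2.3.** For a connecting set $H$, the *face distance* $d_H(u,v)$ is the least $j$ for which there are vertices $u=v_0,\dots,v_j=v$ such that consecutive ones lie on a common face of $(V,H)$.

Thus $d_H$ is half the distance in the *vertex-face graph* of $(V,H)$, the planar bipartite graph that joins each face to the vertices on it.

**Definition 2.4.** A solution $F$ is a *$t$-neighbor* of a solution $A$ if there is a *center* $z\in V$ such that $d_{A\cup F}(z,v)\le t$ for every end $v$ of an edge in $A\triangle F$.

Faces can be long, so a $t$-neighbor may differ from $A$ in arbitrarily many edges. The next two theorems say that this neighborhood always allows progress and can be searched efficiently.

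**Theorem 2.5.** *For $\eta\in(0,1)$ there is $t=O(k/\eta)$, depending only on $k$ and $\eta$, such that every solution $A$ has a $t$-neighbor $F$ with*
$$c(F)\le c(A)-\frac{(1-\eta)\,c(A)-c(\mathrm{OPT})}{n}.$$

To prove this, we partition $V$ into clusters of small diameter with respect to $d_{A\cup\mathrm{OPT}}$. We then replace $A$ by $\mathrm{OPT}$ inside one cluster, keeping both solutions near its boundary.

**Theorem 2.6.** *Given a solution $A$ and an integer $t\ge1$, we can compute in time $f(k,t)\cdot m^{O(k+t)}$ a solution that costs no more than any $t$-neighbor of $A$.*

The difficulty here is that the candidate edges inside a single face of $A$ can create large treewidth. However, for each individual neighbor $F$, the graph $A\cup F$ has bounded treewidth once the parts far from the center are contracted. Each separation in its decomposition can be described by the few places where it crosses the known connected graph $A$. Hence one polynomial-size family of separations serves all neighbors.

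*Proof of Theorem 2.2.* Let $\tau$ be the least bundle cost such that the bundles of cost at most $\tau$ together form a solution, and let $A$ be this solution. Then $c(\mathrm{OPT})\ge\tau$, so $c(A)\le m\cdot c(\mathrm{OPT})$.

Set $\eta=\varepsilon/3$ and take $t$ from Theorem 2.5. Replace $A$ by the output of Theorem 2.6, and do this $\lceil2n\ln(m/\eta)\rceil$ times.

Let $\Phi(A)=(1-\eta)c(A)-c(\mathrm{OPT})$. A step from $A$ to $A_{\rm new}$ satisfies
$$\Phi(A_{\rm new})\le\Big(1-\frac{1-\eta}{n}\Big)\Phi(A).$$
At the end, $\Phi(A)\le\eta\,c(\mathrm{OPT})$. Therefore $c(A)\le\frac{1+\eta}{1-\eta}\,c(\mathrm{OPT})\le(1+\varepsilon)\,c(\mathrm{OPT})$. ∎

### 2.3 Augmentation for unbounded $k$

For fixed $k$, planar $k$-WCAP is the special case of planar $(k+1)$-WECSS in which the edges of $G$ cost nothing. To remove the dependence on $k$, one would like to replace $G$ by the cactus of its minimum cuts. The cactus together with the links need not be planar.

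We show that, after expanding its nodes into connected subgraphs, the cactus can be drawn so that each link crosses it at most four times. Placing vertices at the crossings turns links into bundles.

**Theorem 2.7.** *A planar $k$-WCAP instance can be transformed in polynomial time, with $k$ part of the input, into a planar $3$-BND instance with the following properties. There is one bundle for each link, with the same cost, and all other bundles cost zero. A link set is feasible if and only if its bundles, together with all bundles not corresponding to links, form a solution.*

Theorem 1.1 follows from Theorems 2.2 and 2.7.

## 3 Existence of improving neighbors

We begin with two properties of face distances.

**Lemma 3.1.** *Let $H\subseteq H'\subseteq E$ be connecting.*

*(i) We have $d_H\le d_{H'}$. In particular, the ends of any edge of $G$ have $d_H$-distance at most $1$, and any two vertices of a bundle have $d_H$-distance at most $5$.*

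*(ii) If a nonempty set $W\subseteq V$ contains all ends of edges in $H'\setminus H$, then $d_{H'}(v,W)=d_H(v,W)$ for every $v\in V$.*

*Proof.* Every face of $H'$ is contained in a face of $H$, so $d_H\le d_{H'}$. The rest of (i) follows by taking $H'=E$.

For (ii), take a shortest sequence $v=v_0,\dots,v_j\in W$ in which $v_{i-1}$ and $v_i$ lie on a face $f_i$ of $H$. If all $f_i$ are faces of $H'$, we are done. Otherwise, let $f_i$ be the first that is not. Then $v_{i-1}$ lies on a face of $H'$ properly contained in $f_i$. The boundary of that face contains an edge of $H'\setminus H$, and hence a vertex of $W$. Thus $d_{H'}(v,W)\le i\le j$. ∎

Let $K$ be a set of vertices and edges of $(V,H)$. A *chain in $K$* is a sequence of distinct elements of $K$ in which consecutive elements lie on a common face of $H$. The *vertices of* an element are its ends if it is an edge, and the element itself otherwise. If a chain has $j\ge1$ steps, then every vertex of its first element is within $d_H$-distance $j$ of every vertex of its last element.

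The next lemma is a form of planar cut-cycle duality.

**Lemma 3.2.** *Let $H$ be connecting, and let $K$ be an inclusionwise minimal $u$-$v$ separator for $H$. Then any two elements of $K$ are joined by a chain in $K$.*

*Proof.* By subdividing the edges in $K$, we may assume that $K$ consists of vertices. Suppose that $K$ splits into nonempty sets $K_1,K_2$ such that no face is incident with both. Let $U$ be the component of $u$ after deleting $K$. Every edge leaving $U$ ends in $K$. Let $J$ be the set of those that end in $K_1$.

A facial walk traverses the edges leaving $U$ an even number of times. If one of these traversals uses $J$, then all of them do. So every facial walk uses $J$ an even number of times. Facial walks generate the cycle space, so the same holds for every closed walk.

By minimality, for $i=1,2$ there is a $u$-$v$ path that meets $K$ in a single vertex, and this vertex lies in $K_i$. Such a path leaves $U$ exactly once and does not return. The two paths form a closed walk that uses $J$ exactly once, a contradiction. ∎

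**Lemma 3.3.** *Let $F\subseteq H\subseteq E$, where $H$ is connecting and $F$ is not feasible. Then there are vertices $u\ne v$ and a $u$-$v$ separator $K$ for $H$ such that*

*(i) $K\setminus(H\setminus F)$ has capacity less than $\min\{r(u),r(v)\}$, and hence at most $k-1$ elements;*

*(ii) $K$ contains an edge of $A\setminus F$ for every feasible $A\subseteq H$;*

*(iii) any two elements of $K$ are joined by a chain in $K$.*

*Proof.* Let $K_0$ be a $u$-$v$ separator for $F$ of capacity less than $\min\{r(u),r(v)\}$. Then $K_0\cup(H\setminus F)$ is a $u$-$v$ separator for $H$. Let $K$ be a minimal one contained in it. This gives (i), and Lemma 3.2 gives (iii).

For (ii), note that $K\setminus(H\setminus A)$ is a $u$-$v$ separator for $A$. If $K$ had no edge of $A\setminus F$, this separator would be contained in $K_0$, contradicting the feasibility of $A$. ∎

Our clusters come from padded decompositions, which originate in the work of Klein, Plotkin, and Rao [KPR93].

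**Theorem 3.4** (see [AGGNT19]). *There is an absolute constant $\beta$ with the following property. For every planar graph with positive edge lengths and every $D>0$, there is a random partition of the vertices into clusters such that*

*(i) any two vertices of a cluster have distance at most $D$ in the graph, and*

*(ii) for every vertex $v$ and every $s\ge0$, the closed ball of radius $s$ around $v$ lies in one cluster with probability at least $1-\beta s/D$.*

*Proof of Theorem 2.5.* Set
$$H=A\cup\mathrm{OPT},\qquad s=k+10,\qquad D=\lceil\beta s/\eta\rceil,\qquad t=D+5.$$
Choose one vertex of each bundle as its *anchor*. Apply Theorem 3.4 to the vertex-face graph of $(V,H)$ with edge lengths $1/2$, and restrict the clusters to $V$.

Call a bundle *deep* if the $d_H$-ball of radius $s$ around its anchor lies in one cluster. Each bundle is deep with probability at least $1-\eta$. We can therefore fix a partition in which the deep bundles of $A$ cost at least $(1-\eta)c(A)$.

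For each nonempty cluster $C$, obtain $F_C$ from $A$ in two steps. First remove the deep bundles anchored in $C$. Then add all bundles of $\mathrm{OPT}$ anchored in $C$.

*The set $F_C$ is feasible.* Suppose not, and apply Lemma 3.3 to $F_C\subseteq H$. The separator $K$ meets both $A\setminus F_C$ and $\mathrm{OPT}\setminus F_C$. Take a shortest chain in $K$ from the first of these sets to the second. Its inner elements lie in neither set, so they lie in $K\setminus(H\setminus F_C)$. Hence the chain has at most $k$ steps.

By Lemma 3.1(i), the anchors of the bundles containing the first and last edge of the chain have $d_H$-distance at most $k+10=s$. The first bundle is deep and anchored in $C$, so the last bundle is anchored in $C$ as well. But then the last bundle was added to $F_C$, a contradiction.

*The set $F_C$ is a $t$-neighbor of $A$.* Choose any $z\in C$. Every bundle in $A\triangle F_C$ is anchored in $C$. So each of its vertices $v$ satisfies $d_{A\cup F_C}(z,v)\le d_H(z,v)\le D+5$.

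Finally, each bundle is anchored in exactly one cluster, so
$$\sum_C\big(c(A)-c(F_C)\big)\ \ge\ (1-\eta)\,c(A)-c(\mathrm{OPT}).$$
There are at most $n$ clusters. If the right-hand side is nonnegative, some $F_C$ satisfies the claim. Otherwise $F=A$ does. ∎

## 4 Optimizing over the neighborhood

A connecting set $H$ has *radius at most $R$* if some vertex $z$ satisfies $d_H(z,v)\le R$ for all $v\in V$. We first prove the following statement and then reduce Theorem 2.6 to it.

**Theorem 4.1.** *Given a planar $k$-BND instance with a drawing, a connecting set $A$, and an integer $R\ge k$, we can compute in time $2^{2^{O(R)}}m^{O(R)}$ a solution that costs no more than any solution $F$ for which $A\cup F$ has radius at most $R$.*

### 4.1 A polynomial-size family of separations

A *dart at $v$* is a pair $(v,e)$, where $e\in E$ is incident with $v$. Let $\Omega$ be the set of all darts. We define a graph $\Sigma$ on the vertex set $\Omega$ as follows.

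- For each $v\in V$, list the darts at $v$ in clockwise order, starting anywhere, and connect them by a path in this order.
- For each $e\in A$, join the two darts of $e$.

The graph $\Sigma$ has maximum degree at most $3$. It is connected because $A$ is connecting.

Set $w=30(12R+8)$. Call $X\subseteq\Omega$ *narrow* if at most $w$ edges of $\Sigma$ leave $X$. In a connected graph, the edges leaving a set determine the set up to complementation. Hence there are $m^{O(w)}$ narrow sets, and we can list them in time $m^{O(w)}$.

For a solution $F$, partition $\Omega$ into *atoms*. The darts of each bundle of $F$ form one atom, and every other dart is an atom by itself.

**Lemma 4.2.** *Let $F$ be a solution such that $A\cup F$ has radius at most $R$. Then there is a family $\mathcal X$ of nonempty narrow sets with $\Omega\in\mathcal X$, in which every member is an atom or the disjoint union of two other members.*

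*Proof.* Let $H=A\cup F$. Build a graph $\Pi$ whose vertices are the darts, the vertices of $G$, and the faces of $(V,H)$. It has the following edges:

- the paths of $\Sigma$ through the darts at each vertex;
- an edge from each $v\in V$ to each dart at $v$;
- an edge between the two darts of each $e\in H$;
- for each face $f$ of $H$ and each vertex $v$ on $f$, an edge from $f$ to one dart $(v,e)$ such that $e\in H$ lies on $f$.

The graph $\Pi$ is planar. To see this, draw a small circle around each $v$ and place $(v,e)$ where $e$ meets the circle. Edges of the first kind run along the circles, and edges of the second kind run inside them. Edges of the third kind follow $H$. Edges of the fourth kind form one star in each face of $H$, outside the circles.

Two vertices of $V$ on a common face of $H$ have distance at most $4$ in $\Pi$. So $\Pi$ has ordinary graph radius at most $4R+2$. A planar graph of graph radius $d$ has treewidth at most $3d+1$ [RS84]. Thus $\Pi$ has treewidth at most $12R+7$.

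Let $\Sigma_F$ arise from $\Sigma$ by identifying each atom to a single vertex. The darts and inner vertices of a bundle of $F$ induce a connected subgraph of $\Pi$. These subgraphs are disjoint by Definition 2.1. Since $\Sigma\subseteq\Pi$, the graph $\Sigma_F$ is a minor of $\Pi$, up to loops and parallel edges. It therefore has a tree decomposition with bags of size at most $12R+8$.

By duplicating bags, we may assume that the tree is rooted and binary, and that each atom is assigned to its own leaf, whose bag contains it. For a tree node $x$, let $X_x$ be the union of the atoms assigned to leaves in the subtree of $x$.

An edge of $\Sigma$ leaving $X_x$ joins an atom assigned inside this subtree to an atom assigned outside it. The two atoms share a bag, so one of them belongs to the bag of $x$. An atom has at most $10$ darts, and so meets at most $30$ edges of $\Sigma$. Hence $X_x$ is narrow. The nonempty sets $X_x$ form the required family. ∎

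### 4.2 The dynamic program

We now run a dynamic program of the usual kind for bounded treewidth, but over all narrow sets at once.

For $X\subseteq\Omega$, let $V(X)$ be the set of vertices with a dart in $X$, and let $\partial X=V(X)\cap V(\Omega\setminus X)$. The path through the darts at a vertex of $\partial X$ contains an edge leaving $X$. So $|\partial X|\le w$ if $X$ is narrow.

A *partial solution on $X$* is a union $P$ of bundles whose darts all lie in $X$. A *labeling of $X$* is a map $\varphi\colon V(X)\to\{0,1,*\}$. Its *type* is $(\varphi|_{\partial X},r_0,r_1)$, where $r_i$ is the largest requirement of a vertex labeled $i$, or $0$ if there is none. Its *value* is
$$\operatorname{val}_P(\varphi)=\big|\{e\in P:\text{ the ends of $e$ are labeled $0$ and $1$}\}\big|+\sum_{v\in V(X)\setminus\partial X:\ \varphi(v)=*}q(v).$$

The *signature* of $P$ on $X$ records, for each type, the least value of a labeling of that type, truncated at $k$. Types that do not occur receive the entry $k$. A narrow set admits at most $(k+1)^{3^w(k+1)^2}=2^{2^{O(R)}}$ signatures.

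**Lemma 4.3.**

*(i) The signature of a partial solution on $\Omega$ determines whether it is feasible.*

*(ii) Let $X$ be the disjoint union of $X_1$ and $X_2$, all three narrow, and let $P_i$ be a partial solution on $X_i$. The signature of $P_1\cup P_2$ on $X$ can be computed from $X_1$, $X_2$, and the signatures of $P_1$ and $P_2$.*

*Proof.* (i) We have $\partial\Omega=\emptyset$. We claim that $P$ is feasible if and only if every labeling has value at least $\min\{r_0,r_1\}$. This condition can be read off the signature.

If a labeling violates the condition, then both labels $0$ and $1$ occur. Choose vertices $u,v$ attaining $r_0,r_1$. The vertices labeled $*$ and the edges of $P$ between labels $0$ and $1$ form a $u$-$v$ separator of too small capacity.

Conversely, let $K$ be a $u$-$v$ separator of too small capacity. Label $K\cap V$ by $*$, the component of $u$ in $(V,P)-K$ by $0$, and all other vertices by $1$. This labeling violates the condition.

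(ii) We have $V(X_1)\cap V(X_2)=\partial X_1\cap\partial X_2$ and $\partial X\subseteq\partial X_1\cup\partial X_2$. A labeling of $X$ is a pair of labelings of $X_1$ and $X_2$ that agree on $\partial X_1\cap\partial X_2$. Whether they agree, and the type of their union, depend only on their types.

The value of the union is the sum of the two values and the capacities of the vertices labeled $*$ in $(\partial X_1\cap\partial X_2)\setminus\partial X$. This last term also depends only on the types. Minimizing over pairs of types therefore gives the signature. Truncation at $k$ is harmless because all terms are nonnegative. ∎

*Proof of Theorem 4.1.* Process the nonempty narrow sets $X$ by increasing size. For each $X$, consider the following candidates:

- the empty set, if $X$ is a single dart;
- the bundle $B$, if $X$ is the set of darts of $B$;
- all unions $P_1\cup P_2$, where $X_1,X_2$ are nonempty narrow sets partitioning $X$ and $P_i$ is stored for $X_i$.

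For each signature that occurs, store one cheapest candidate. Signatures are computed directly in the first two cases, and by Lemma 4.3(ii) in the third. Return a cheapest feasible set stored for $\Omega$, or $E$ if there is none. The running time is as claimed.

Let $F$ be a solution such that $A\cup F$ has radius at most $R$, and take $\mathcal X$ from Lemma 4.2. Let $F[X]$ be the union of the bundles of $F$ whose darts lie in $X$. We show by induction that, for each $X\in\mathcal X$, some set stored for $X$ has the signature of $F[X]$ and costs at most $c(F[X])$.

If $X$ is an atom, then $F[X]$ is itself a candidate. Otherwise, $X$ is the disjoint union of $X_1,X_2\in\mathcal X$. Both are unions of atoms, so $F[X]$ is the disjoint union of $F[X_1]$ and $F[X_2]$. The union of the two sets given by induction is a candidate for $X$ and costs at most $c(F[X])$. By Lemma 4.3(ii), it has the signature of $F[X]$.

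Taking $X=\Omega$ and applying Lemma 4.3(i) completes the proof. ∎

### 4.3 Proof of Theorem 2.6

Fix a solution $A$ and a possible center $z$. The *level* of a vertex $v$ is $d_A(z,v)$. A bundle is *active* if all its vertices have level at most $t$. A vertex is *far* if its level exceeds $t+k$. Let $A_0$ be the union of the inactive bundles of $A$.

We construct a planar $k$-BND instance $I_z$ as follows.

1. Delete all inactive bundles that are not in $A$.
2. Make each edge of $A_0$ a bundle of cost zero.
3. Contract each component of the subgraph of $(V,A)$ induced by the far vertices, and delete loops. Give each resulting vertex capacity $k$ and the largest requirement in its component.

The drawing is inherited from $G$, and active bundles are unaffected. Call $F\subseteq E$ *admissible* if it is the union of $A_0$ and some active bundles, and write $F'$ for its image in $I_z$. The cost of $F'$ is $c(F)-c(A_0)$.

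**Lemma 4.4.** *An admissible set $F$ is feasible if and only if $F'$ is feasible in $I_z$.*

*Proof.* Suppose that $F'$ has a $u'$-$v'$ separator of too small capacity. Its capacity is less than $k$, so it contains no image of a far vertex. Choose preimages $u,v$ of $u',v'$ with the largest requirements. Every $u$-$v$ path in $F$ maps to a $u'$-$v'$ walk in $F'$. So the same set is a $u$-$v$ separator for $F$, and $F$ is not feasible.

Conversely, suppose that $F$ is not feasible. Apply Lemma 3.3 with $H=A\cup F$ to obtain $u,v,K$. Here $H\setminus F=A\setminus F$. This set meets $K$, and the ends of its edges have level at most $t$.

For $y\in K$, take a shortest chain from $K\cap(A\setminus F)$ to $y$. All its elements except the first lie in $K\setminus(H\setminus F)$, so it has at most $k-1$ steps. Since $d_A\le d_H$, no vertex of $y$ is far.

Thus the contracted components are disjoint from $K$. Their edges lie in $A_0\subseteq F$. The set $K\setminus(H\setminus F)$ separates $u$ from $v$ in $F$, so the images of $u$ and $v$ are distinct and this set separates them in $F'$. Its capacity is unchanged, and requirements have not decreased. Hence $F'$ is not feasible. ∎

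**Lemma 4.5.** *If $F$ is a $t$-neighbor of $A$ with center $z$, then $F$ is admissible, and $A'\cup F'$ has radius at most $2t+k+1$ in $I_z$.*

*Proof.* Since $d_A\le d_{A\cup F}$, all bundles in $A\triangle F$ are active. So $F$ is admissible.

Let $W$ consist of $z$ and the ends of the edges in $F\setminus A$. Every vertex of $W$ is within $d_{A\cup F}$-distance $t$ of $z$. By Lemma 3.1(ii), every vertex $v$ satisfies
$$d_{A\cup F}(z,v)\le t+d_{A\cup F}(v,W)=t+d_A(v,W)\le t+d_A(z,v).$$

Because $A$ is connecting, each contracted component contains a vertex adjacent to one that is not far. Hence every vertex of $I_z$ is the image of a vertex of level at most $t+k+1$.

When an edge is contracted or a loop is deleted, vertices on a common face remain on a common face. So face distances do not increase, and the bound follows. ∎

*Proof of Theorem 2.6.* For every $z\in V$, the set $A$ is admissible, so $A'$ is a solution of $I_z$. Apply Theorem 4.1 to $I_z$, $A'$, and $R=2t+k+1$. Add the image of $A_0$ to the output, at no cost. The result is the image of an admissible set, which is feasible by Lemma 4.4. By Lemmas 4.4 and 4.5, this set costs no more than any $t$-neighbor with center $z$. Return the cheapest of these $n$ solutions. ∎

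## 5 Reducing planar $k$-WCAP to connectivity three

In this section we prove Theorem 2.7. Let $(G=(V,E),L,c)$ be a feasible planar $k$-WCAP instance, and let $\delta(S)$ denote the set of edges of $G$ leaving $S$.

### 5.1 The structure of minimum cuts

Fix a root $\rho\in V$, and let
$$\mathcal C=\{S\subseteq V\setminus\{\rho\}:|\delta(S)|=k\}.$$
This family can be listed in polynomial time [NNI97]. A link set is feasible exactly when it contains a link leaving each member of $\mathcal C$. For $S\in\mathcal C$, both $G[S]$ and $G[V\setminus S]$ are connected, since $\delta(S)$ is a minimum cut.

Two sets *cross* if they intersect and neither contains the other. Let $\mathcal L$ be the laminar family of those members of $\mathcal C$ that cross no member of $\mathcal C$. We view $\mathcal L\cup\{V\}$ as a tree under inclusion. We write $S^+$ for the parent of $S$, with $V^+=V$.

Call $S\in\mathcal L$ *cyclic* if its children partition $S$ and can be numbered $S_1,\dots,S_p$, with $p\ge3$, so that cyclically consecutive sets in $(V\setminus S,S_1,\dots,S_p)$ are joined by exactly $k/2$ edges. The set $V$ is not cyclic.

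We use the cactus theorem in the following rooted form. The cyclic sets correspond to the cycles of length at least four in the cactus.

**Theorem 5.1** ([DKL76]; see also [FF09]). *The family $\mathcal C$ consists of the members of $\mathcal L$ and the unions $S_i\cup S_{i+1}\cup\dots\cup S_j$, $1\le i\le j\le p$, of consecutive children of cyclic sets.*

**Lemma 5.2.** *Let $S\in\mathcal L$.*

*(i) If $S^{++}\ne V$, then $G[S^{++}\setminus S]$ is connected.*

*(ii) Some edge joins $S$ to $S^+\setminus S$. If $S$ is cyclic, then each of $S_1$ and $S_p$ is joined to $S^+\setminus S$ by an edge.*

*Proof.* (i) Suppose that $S^{++}\setminus S$ splits into nonempty sets $Z_1,Z_2$ with no edge between them. Then
$$|\delta(S\cup Z_1)|+|\delta(S\cup Z_2)|=|\delta(S)|+|\delta(S^{++})|=2k,$$
so both sets $S\cup Z_i$ belong to $\mathcal C$. The set $S^+$ meets one of the $Z_i$, say $Z_1$. It does not cross $S\cup Z_2$, so it contains $Z_2$. By symmetry it then contains $Z_1$. This gives $S^+=S^{++}$, which is impossible when $S^{++}\ne V$.

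(ii) The first claim holds because $G[S^+]$ is connected. For the second, let $i\in\{1,p\}$, and suppose that all $k/2$ edges from $S_i$ to $V\setminus S$ end outside $S^+$. Then $S^+\ne V$ and
$$|\delta(S^+\setminus S_i)|=k-k/2+k/2=k.$$
So $S^+\setminus S_i$ is a member of $\mathcal C$ that crosses $S$, a contradiction. ∎

### 5.2 The construction

Draw $G+L$ on the sphere. For $S\in\mathcal L$, the graph $(G+L)[S]$ is connected, and all of $V\setminus S$ lies in one of its faces. Take a thin neighborhood of its drawing, and let $\gamma_S$ be the boundary component lying in that face.

The simple closed curve $\gamma_S$ bounds a disc containing $S$. It crosses each edge or link leaving $S$ once and meets nothing else. By using thicker neighborhoods for larger sets, we make the curves pairwise disjoint, with discs that are nested or disjoint just as the sets are. The *region* of $P\in\mathcal L\cup\{V\}$ is its closed disc, or the whole sphere if $P=V$, minus the open discs of its children.

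The *apex* of an edge or link $e$ is the smallest member of $\mathcal L\cup\{V\}$ containing both its ends. We *mark* the crossing of $e$ with $\gamma_S$ if $S$ is a child or a grandchild of the apex of $e$. Equivalently, $e$ joins $S$ to $S^{++}\setminus S$. Each edge or link receives at most four marks. Let $Y_S$ be the set of marks on $\gamma_S$, which is nonempty by Lemma 5.2(ii).

**Lemma 5.3.** *The marks in $Y_S$ are consecutive among the crossings on $\gamma_S$.*

*Proof.* If $S^{++}=V$, all crossings are marked. Otherwise, marked crossings lead to $S^{++}\setminus S$, and unmarked ones lead to $V\setminus S^{++}$. Both sets induce connected subgraphs of $G$, the first by Lemma 5.2(i). Four alternating crossings would give two disjoint curves outside the disc of $S$ whose ends alternate on $\gamma_S$. This is impossible. ∎

We define a graph $G_0$ whose vertices are $V$ and all marks. Its edges are as follows.

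(a) For each $S\in\mathcal L$, connect $Y_S$ by a path along an arc of $\gamma_S$ that contains no unmarked crossing. Take three copies of each edge of this path.

(b) For each non-cyclic $P\in\mathcal L\cup\{V\}$ and each $e\in E$ with apex $P$, take three copies of the segment of $e$ in the region of $P$.

(c) For each non-cyclic $S\in\mathcal L$, choose an edge of $G$ from $S$ to $S^+\setminus S$. Take two copies of its segment in the region of $S$.

(d) For each cyclic $S$, choose one edge of $G$ from $S_i$ to $S_{i+1}$ for each $i<p$, and one from each of $S_1$ and $S_p$ to $S^+\setminus S$. Take one copy of the segment of each chosen edge in the region of $S$.

The choices in (c) and (d) are possible by Lemma 5.2(ii). Every segment taken in the region of a set $P$ belongs to an edge with apex $P$ or $P^+$. So its ends are marks or vertices of $V$.

Subdivide each link at its marks and add the resulting paths to $G_0$. The graph obtained is planar: all its edges follow edges of $G$, links, or the arcs from (a), and these arcs are crossed only at marks.

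Each subdivided link becomes a bundle with the cost of the link. It has at most five edges, and its inner vertices lie on no other link. Each edge of $G_0$ becomes a bundle of cost zero. We set $r\equiv q\equiv3$, so feasibility means $3$-edge-connectivity.

The order of the crossings on $\gamma_S$ is the order of the edges and links around the vertex obtained by contracting $S$. Hence the construction takes polynomial time.

### 5.3 Proof of Theorem 2.7

**Lemma 5.4.** *The graph $G_0$ is $2$-edge-connected. Let $\mathcal U$ be the family of vertex sets of $G_0$ that avoid $\rho$ and are left by exactly two edges. Then $\{U\cap V:U\in\mathcal U\}=\mathcal C$. Moreover, for $U\in\mathcal U$, $W=U\cap V$, and $T\in\mathcal L$,*
$$T\subsetneq W\ \Longrightarrow\ Y_T\subseteq U,\qquad\qquad T\not\subseteq W\ \Longrightarrow\ Y_T\cap U=\emptyset.\tag{1}$$

*Proof.* A cut with at most two edges contains no tripled edge. So we may contract the components formed by the edges from (a) and (b). These components are of two kinds.

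- For each non-cyclic $P\in\mathcal L\cup\{V\}$, there is a component $Q_P$. It consists of the vertices of $P$ that lie in no child, together with the sets $Y_T$ of the children $T$ of $P$. It is connected because $G[P]$ is.
- For each child $T$ of a cyclic set, $Y_T$ is a component.

After contraction, each $S\in\mathcal L$ contributes one cycle through the component containing $Y_S$. If $S$ is non-cyclic, this cycle has length two and its other node is $Q_S$. If $S$ is cyclic, its other nodes are $Y_{S_1},\dots,Y_{S_p}$, in this order.

Start from $Q_V$, which contains $\rho$, and add these cycles with parents before children. Each new cycle meets the existing graph in exactly one node. Hence the result is a cactus. It is $2$-edge-connected, and its $2$-cuts are exactly the pairs of edges on a common cycle.

For non-cyclic $S$, the only such pair cuts off the set $U$ consisting of $W=S$ and all $Y_T$ with $T\subsetneq S$. For cyclic $S$, the pairs correspond to the intervals $1\le i\le j\le p$. Here $U$ consists of $W=S_i\cup\dots\cup S_j$ and all $Y_T$ with $T$ contained in one of $S_i,\dots,S_j$.

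In both cases (1) holds. By Theorem 5.1, the sets $W$ that occur are exactly the members of $\mathcal C$. ∎

*Proof of Theorem 2.7.* Let $U\in\mathcal U$ and $W=U\cap V$. We claim that the path of a link $\ell$ has an edge leaving $U$ if and only if $\ell$ leaves $W$. If $\ell$ leaves $W$, this is clear.

Otherwise, consider a mark of $\ell$ on a curve $\gamma_T$. The set $T$ contains exactly one end of $\ell$.

- If both ends of $\ell$ lie outside $W$, then $T\not\subseteq W$. By (1), the mark lies outside $U$.
- If both ends lie in $W$, then $T$ meets $W$ but does not contain it. Since $T$ does not cross $W$, we get $T\subsetneq W$. By (1), the mark lies in $U$.

In either case the whole path stays on one side of $U$, which proves the claim.

By Lemma 5.4, a link set therefore covers every member of $\mathcal C$ if and only if its paths cover every $2$-cut of $G_0$. The latter holds exactly when adding these paths makes $G_0$ $3$-edge-connected. ∎
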